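\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{quest}{Question}
\newtheorem{Step}{Step}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Nowhere continuous weakly $p$-harmonic maps]
{Can a weakly $p$-harmonic map be discontinuous everywhere?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rivi\`ere proved in 1995 that a weakly harmonic map can be discontinuous at every point. We prove the same for weakly $p$-harmonic maps in dimension $n$, for every $1<p<n$ and a suitable closed target. The main case is that of an integer $p\ge 3$. The target can then be the round sphere $\Sp^{(p+1)/2}$ if $p\equiv 3 \pmod 4$, a complex projective space if $p$ is odd, and a connected sum of two products of spheres in general. For these targets, every boundary datum, even a constant one, has infinitely many nowhere continuous weakly $p$-harmonic extensions, with energies arbitrarily close to the minimum. They are obtained by minimizing a perturbation of the $p$-energy which counts Hopf singularities on many scales.
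\end{abstract}

\maketitle

\section{Introduction}\label{SectIntro}

Let $\Omega\subset\R^n$ be a nonempty bounded open set and let $1<p<n$. Let $N$ be a closed connected Riemannian manifold, isometrically embedded in $\R^\nu$. We fix $r_0>0$ such that the nearest point projection $\Pi$ onto $N$ is smooth in the $r_0$-neighborhood of $N$. For $u\in W^{1,p}(\Omega,N)$ and $U\subset\Omega$, we write
$$E(u;U)=\int_U|du|^p\,dx\,,\qquad E(u)=E(u;\Omega)\,.$$
The map $u$ is \emph{weakly $p$-harmonic} if $t=0$ is a critical point of $t\mapsto E(\Pi(u+t\psi))$ for all $\psi\in C^\infty_c(\Omega,\R^\nu)$. Equivalently,
\begin{equation}\label{EL}
-\operatorname{div}\left(|du|^{p-2}du\right)=|du|^{p-2}A(u)(du,du)
\end{equation}
in the sense of distributions, where $A$ is the second fundamental form of $N$.

Minimizers of $E$ are H\"older continuous outside a closed set of measure zero, by Hardt--Lin \cite{HL} and Luckhaus \cite{Lu}. Partial regularity also holds for stationary solutions of \eqref{EL} when $p=2$, by Evans \cite{Ev} and Bethuel \cite{Be93}, and when $N$ is homogeneous (see Toro--Wang \cite{TW}). On the other hand, Rivi\`ere \cite{Ri95} showed that every nonconstant smooth map from the boundary of the ball of $\R^3$ to $\Sp^2$ has a weakly harmonic extension which is discontinuous everywhere. A nonconstant weakly harmonic map from this ball to $\Sp^2$ with constant trace was found only recently, by Ziener \cite{Zi}.

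Both constructions are for $p=2$. On the strength of Rivi\`ere's example, general weak solutions of \eqref{EL} are expected to have no regularity at all for any $p<n$; see for instance Schikorra--Strzelecki \cite[Section 2]{SS}. To our knowledge, however, no nowhere continuous solution was known for any integer $p\ge3$ and any closed target.

\begin{quest}\label{Q}
For which $p\in(1,n)$ is there a weakly $p$-harmonic map, from the ball of $\R^n$ to some closed manifold, which is continuous at no point?
\end{quest}

Our answer involves a topological condition on $N$. Let $p\ge 3$ be an integer, and set $m=p+1$ and $\T^m=\R^m/\Z^m$. For $j<m$, restriction is an isomorphism $H^j(\T^m;\R)\to H^j(\T^m\setminus\{0\};\R)$, and we identify these two spaces. We say that $N$ \emph{satisfies $(H_p)$} if there are closed smooth forms $\alpha,\beta$ on $N$, of degrees $a,b\ge2$ with $a+b=m$, and a continuous map $\varphi:\T^m\setminus\{0\}\to N$, such that
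\begin{equation}\tag{$H_p$}
\alpha\wedge\beta=0\ \text{ on }N\,,\qquad
\varphi^*[\alpha]\smile\varphi^*[\beta]\neq0\ \text{ in }H^m(\T^m;\R)\,.
\end{equation}
This condition does not depend on the metric of $N$. The model case is $p=3$ and $N=\Sp^2$, with $\alpha=\beta$ the area form.

Given $g\in W^{1,p}(\Omega,N)$, we set
$$X=\left\{u\in W^{1,p}(\Omega,N):u-g\in W^{1,p}_0(\Omega,\R^\nu)\right\},\qquad e=\min_XE\,.$$
The \emph{essential range} of $u$ on $U$ is the smallest closed set which contains $u(x)$ for a.e. $x\in U$.

\begin{thm}[Nowhere continuous solutions]\label{MainThm}
Let $1<p<n$. Assume that
\begin{enumerate}
\item either $p\ge3$ is an integer and $N$ satisfies $(H_p)$,
\item or $p$ is not an integer and $N=\Sp^{\lfloor p\rfloor}$.
\end{enumerate}
Then, for all $g\in W^{1,p}(\Omega,N)$ and $\varepsilon\in(0,1]$, there is $u\in X$ with $e<E(u)\le e+\varepsilon$ such that
\begin{equation}\label{OuterMin}
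E(\Pi(u+\psi))\ge E(u)\quad\text{for all }\psi\in C_c^\infty(\Omega,\R^\nu)\text{ with }\|\psi\|_\infty<r_0\,,
\end{equation}
and such that the essential range of $u$ on a nonempty open subset of $\Omega$ is never contained in a contractible open subset of $N$. In particular, $u$ is weakly $p$-harmonic and no representative of $u$ is continuous at any point.
\end{thm}

When $N$ is a sphere, the essential range of $u$ on every ball is thus the whole sphere. When $g$ is constant, we get nowhere continuous solutions with constant trace and arbitrarily small energy. By \eqref{OuterMin}, all these solutions are stable under outer variations.

\begin{cor}[Explicit targets]\label{CorTargets}
Let $p\ge3$ be an integer and let $n>p$. Let $N$ be one of the following manifolds, with an arbitrary metric:
\begin{enumerate}
\item the sphere $\Sp^{2l}$, if $p=4l-1$;
\item the projective space $\mathbb{CP}^l$, if $p=2l+1$;
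\item the connected sum $(\Sp^2\times\Sp^{p-1})\#(\Sp^2\times\Sp^{p-1})$, for any $p$.
\end{enumerate}
Then, for every $g\in W^{1,p}(\Omega,N)$, the set $X$ contains infinitely many nowhere continuous weakly $p$-harmonic maps.
\end{cor}

For instance, there are nowhere continuous weakly $3$-harmonic maps from the ball of $\R^4$ to the round $\Sp^2$. We also obtain a complete answer to Question \ref{Q}.

\begin{cor}[All exponents]\label{CorAll}
For every $n\ge2$ and every $p\in(1,n)$, there are a closed manifold $N$ and a nowhere continuous weakly $p$-harmonic map from the unit ball of $\R^n$ to $N$.
\end{cor}

The target is a round sphere in Corollary \ref{CorAll}, except when $p\ge4$ is an integer with $p\not\equiv3\pmod 4$. We do not know whether a round sphere can be used for these exponents.

Part (1) of Theorem \ref{MainThm} is our main result. Part (2) is elementary, because topological singularities are preserved by weak convergence when $p$ is not an integer. We include it for completeness and do not claim it as new; see Chen--Hardt \cite{CH} on prescribing the singularities of $p$-harmonic maps. When $p$ is an integer, singularities can disappear in a weak limit through concentration of energy, and this is the difficulty to overcome.

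Following Bethuel--Brezis--Coron \cite{BBC}, we minimize $E$ plus a term which depends only on the topological singularities, and so does not change \eqref{EL}. Our term rewards singularities in every ball. The reward must exceed the energy needed to create the singularities, yet stay below the energy lost when they disappear. The two requirements are compatible for a reason discovered by Bethuel \cite{Be20}, in his counterexample to the weak density of smooth maps in $W^{1,3}(\Omega,\Sp^2)$. A Hopf charge $d$ costs an energy of order $|d|^{p/(p+1)}$ on a $p$-dimensional slice (Rivi\`ere \cite{Ri98}, for $p=3$). This exponent is critical for branched transport in dimension $p+1$ (Devillanova--Solimini \cite{DS}). As a result, removing a large lattice of singularities costs logarithmically more than creating it. Detaille--Van Schaftingen \cite{DVS} extended Bethuel's result by means of periodic maps, and our test maps are of their type. Recording singularities by Hopf invariants on slices is due to Hardt--Rivi\`ere \cite{HR}. The new ingredients here are the functional \eqref{DefGamma}, the estimate \eqref{KeyEst} along arbitrary weakly converging sequences, and their use to solve \eqref{EL}.

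Section \ref{SectProofs} derives all the above statements from Propositions \ref{PropGamma} and \ref{PropTest}, which are established in Sections \ref{SectFlux} and \ref{SectTest} respectively. Appendix \ref{App} contains the facts on Hopf invariants that we use.

\section{Proof of the main results}\label{SectProofs}

We first deduce the corollaries from Theorem \ref{MainThm}.

\begin{proof}[Proof of Corollary \ref{CorTargets}]
It is enough to check $(H_p)$, since letting $\varepsilon\to0$ in Theorem \ref{MainThm} then gives infinitely many distinct energies. The punctured torus deformation retracts onto the $p$-skeleton $Y$ of the standard cell structure of $\T^m$, so we only need to define $\varphi$ on $Y$.

Consider the product $\T^a\times\T^b\to\Sp^a\times\Sp^b$ of two maps of degree one. The generators of the two spheres pull back to classes $c_1,c_2$ with $c_1\smile c_2\ne0$. By cellular approximation, the restriction of this product to $Y$ is homotopic to a map $\varphi_0:Y\to\Sp^a\vee\Sp^b$.

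In Case (1), let $a=b=2l$ and let $\alpha=\beta$ be a volume form of integral one. Let $\varphi$ be $\varphi_0$ followed by the folding map onto $\Sp^{2l}$. Then $\varphi^*[\alpha]=c_1+c_2$. Since the degrees are even, its square is $2c_1\smile c_2\neq0$.

In Case (2), let $\alpha$ represent the generator of $H^2(\mathbb{CP}^l;\Z)$ and let $\beta=\alpha^l$. The integral class $c=\sum_{i=1}^{l+1}[dx_{2i-1}\wedge dx_{2i}]$ is induced by a map $\T^m\to\mathbb{CP}^\infty$. Its restriction to $Y$ is homotopic to a map $\varphi$ into $\mathbb{CP}^l$, and $c\smile c^l\ne0$. In Cases (1) and (2), $\alpha\wedge\beta=0$ because $\dim N<m$.

In Case (3), let $a=2$ and $b=p-1$. The manifold $N$ is the double of the complement of a ball in $\Sp^a\times\Sp^b$. Hence it contains $\Sp^a\vee\Sp^b$ as a retract. Let $\varrho=(\varrho_1,\varrho_2):N\to\Sp^a\times\Sp^b$ be smooth and uniformly close to the retraction. Its image misses a nonempty open set $U\times V$. Let $\alpha_0,\beta_0$ be top degree forms on the two spheres, of integral one, supported in $U$ and $V$. Then $(H_p)$ holds with $\alpha=\varrho_1^*\alpha_0$, $\beta=\varrho_2^*\beta_0$ and $\varphi=\varphi_0$.
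\end{proof}

\begin{proof}[Proof of Corollary \ref{CorAll}]
For $p=2$, take the map of \cite{Ri95}, extended so as to be independent of the last $n-3$ variables. For $p\ne2$, apply Corollary \ref{CorTargets} or Part (2) of Theorem \ref{MainThm}.
\end{proof}

We use two standard facts about a smooth $j$-form $\gamma$ on $N$ and maps in $W^{1,p}(\Omega,N)$:
\begin{align}
&d(u^*\gamma)=u^*(d\gamma)\ \text{ in the sense of distributions, if }j+1\le p\,;\label{Pull1}\\
&u_k\rightharpoonup u\text{ in }W^{1,p}\ \Longrightarrow\ u_k^*\gamma\rightharpoonup u^*\gamma\text{ in }L^{p/j},\ \text{ if }1\le j<p\,.\label{Pull2}
\end{align}
The first one follows by extending $\gamma$ to $\R^\nu$ and mollifying $u$. It also holds for forms on $\R^n\times N$, pulled back by $x\mapsto(x,u(x))$. The second one is the weak continuity of minors.

If $u_k\rightharpoonup u$ in $W^{1,p}$, we measure the concentration of energy by
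\begin{equation}\label{DefKappa}
\kappa_M=\limsup_{k\to\infty}\int_{\{|du_k|>M\}}|du_k|^p\,dx\,,\qquad \kappa=\lim_{M\to\infty}\kappa_M\,.
\end{equation}
Then
\begin{equation}\label{Defect}
\limsup_{k\to\infty}E(u_k)\ge E(u)+\kappa\,.
\end{equation}
To see this, let $h_M(r)=r^p$ on $[0,M]$, continued by its tangent line for $r>M$. This function is convex and nondecreasing, and $h_M(r)\le \min(r^p,pM^{p-1}r)$. Hence, for $M'>M$,
$$r^p\ge h_M(r)+\left(1-p(M/M')^{p-1}\right)r^p\,\mathbf 1_{\{r>M'\}}\,.$$
Put $r=|du_k|$, integrate, and use the weak lower semicontinuity of $\int h_M(|du|)$. Letting $k$, then $M'$, then $M$ tend to infinity gives \eqref{Defect}.

We now define the perturbation, in the setting of Part (1). Multiplying $\alpha$ by a constant, we assume that the class in $(H_p)$ has integral one over $\T^m$. For $x\in\R^n$ and $r>0$, consider the $m$-dimensional cube
$$Q(x,r)=x+[0,r]^m\times\{0\}^{n-m}\,.$$
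For $u\in W^{1,p}(\Omega,N)$, fixed $r$ and a.e. $x$ with $Q(x,r)\subset\Omega$, the restriction of $u$ to $\partial Q(x,r)$ has a Hopf invariant
\begin{equation}\label{DefH}
H_u(x,r)=\int_{\partial Q(x,r)}\eta\wedge u^*\beta\,,\qquad\text{where } d\eta=u^*\alpha\text{ on }\partial Q(x,r)
\end{equation}
(see Appendix \ref{App}). Let $B\Subset\Omega$ be a ball of radius $R$, and let $\lambda B$ denote the concentric ball of radius $\lambda R$. Given an integer $J\ge1$ and $\delta>0$ such that
\begin{equation}\label{DefRho}
\rho:=\sqrt m\,2^J\delta\le R/8\,,
\end{equation}
we set
\begin{equation}\label{DefGamma}
\Gamma_{B,J,\delta}(u)=\frac{1}{J\delta^{p}}\sum_{j=1}^J\int_{\frac12B}\min\left(2^{-jm}\,|H_u(x,2^j\delta)|,\,1\right)dx\,.
\end{equation}
The essential point in the next statement is the factor $1/J$ in \eqref{KeyEst}, with a constant independent of $J$ and $\delta$.

\begin{prop}\label{PropGamma}
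In the setting of Part (1) of Theorem \ref{MainThm}, let $B\Subset\Omega$ be a ball. There is $C_B>0$ such that, for all $J,\delta$ satisfying \eqref{DefRho}, the functional $\Gamma=\Gamma_{B,J,\delta}$ has the following properties on $W^{1,p}(\Omega,N)$.
\begin{enumerate}
\item[(a)] $\Gamma(\Pi(u+\psi))=\Gamma(u)$ for all $\psi$ as in \eqref{OuterMin}.
\item[(b)] $\Gamma(u)=0$ if the essential range of $u$ on $B$ lies in a contractible open subset of $N$.
\item[(c)] There is $K=K(B,J,\delta)$ such that $|\Gamma(u)-\Gamma(v)|\le Kr^{n-p}$ whenever $u=v$ outside a ball of radius $r\le1$.
\item[(d)] If $u_k\rightharpoonup u$ in $W^{1,p}$ and $\kappa$ is given by \eqref{DefKappa}, then
\begin{equation}\label{KeyEst}
\limsup_{k\to\infty}|\Gamma(u_k)-\Gamma(u)|\le\frac{C_B}{J}\,\kappa\,.
\end{equation}
\end{enumerate}
\end{prop}

The second proposition provides the test maps. They saturate all $J$ scales in \eqref{DefGamma} at once, at a cost per unit volume which does not depend on $J$.

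\begin{prop}\label{PropTest}
Let $1<p<n$.
\begin{enumerate}
\item[(a)] Let $W\in W^{1,p}_{loc}(\R^n,N)$ be $\Z^n$-periodic. There is $C_0=C_0(n,p,N,W)$ with the following property. If $u\in X$, $B_{6\rho}(x_0)\Subset\Omega$ and $0<\delta\le\rho$, then there are $v\in X$, $y\in B_\rho(x_0)$ and $z\in\R^n$ such that $v=u$ outside $B_{6\rho}(x_0)$, $v(x)=W(x/\delta+z)$ in $B_{2\rho}(y)$, and
\begin{equation}\label{TestEnergy}
E(v;B_{6\rho}(x_0))\le C_0\left(E(u;B_{6\rho}(x_0))+\delta^{-p}|B_\rho(0)|\right).
\end{equation}
\item[(b)] In the setting of Part (1) of Theorem \ref{MainThm}, there is a $\Z^n$-periodic map $W\in W^{1,p}_{loc}(\R^n,N)$ such that $|H_W(x,r)|=r^m$ for all integers $r\ge1$ and a.e. $x\in\R^n$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{MainThm}, Part (1): integer exponents]
Let $W$ be given by Proposition \ref{PropTest}(b), let $C_0$ be the corresponding constant, and set $L=2C_0+3$. Fix balls $B^i\Subset\Omega$, $i\ge1$, of radii $R_i$, such that every nonempty open subset of $\Omega$ contains one of them.

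\smallskip
\noindent\textbullet~(1) \emph{Choice of the parameters.} Set $\tau_0=\varepsilon$. We choose $J_i$ and $\delta_i$ by induction, and write
$$\rho_i=\sqrt m\,2^{J_i}\delta_i\,,\qquad \tau_i=\delta_i^{-p}|B_{\rho_i}(0)|\,,\qquad \Gamma_i=\Gamma_{B^i,J_i,\delta_i}\,,\qquad K_i=K(B^i,J_i,\delta_i)\,.$$
The ratio $\tau_i/\rho_i^{n-p}=|B_1(0)|\,m^{p/2}2^{pJ_i}$ does not depend on $\delta_i$. We can therefore first take $J_i$ so large that, for every choice of $\delta_i$,
\begin{equation}\label{ChoiceJ}
\frac{L\,C_{B^i}}{J_i}\le2^{-i}\,,\qquad L\sum_{l<i}K_l\,(6\rho_i)^{n-p}\le\tau_i\,.
\end{equation}
Once $J_i$ is fixed, we have $\rho_i\to0$, $\tau_i\to0$ and $\tau_i/\rho_i^n\to\infty$ as $\delta_i\to0$, since $0<p<n$. We take $\delta_i$ so small that
\begin{equation}\label{ChoiceDelta}
\rho_i\le\frac{\min(R_i,1)}{8}\,,\qquad L\tau_i\le\frac{\tau_{i-1}}2\,,\qquad \left(\frac{24\rho_i}{R_i}\right)^n(e+1)\le\tau_i\,.
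\end{equation}
The second condition gives
\begin{equation}\label{Tail}
L\sum_{l>i}\tau_l\le\tau_i\qquad\text{for all }i\ge0\,.
\end{equation}
For $u\in X$, we define
$$F(u)=E(u)-L\sum_{i\ge1}G_i(u)\,,\qquad G_i(u)=\min(\Gamma_i(u),\tau_i)\,.$$
By \eqref{Tail}, we have $E-\varepsilon\le F\le E$.

\smallskip
\noindent\textbullet~(2) \emph{The functional $F$ has a minimizer.} A minimizing sequence $(u_k)$ has bounded energy. Up to a subsequence, it converges weakly and a.e. to some $u\in X$. Let $\kappa$ be as in \eqref{DefKappa}. Since $0\le G_i\le\tau_i$ and $\sum\tau_i<\infty$, we get from \eqref{KeyEst} and \eqref{ChoiceJ} that
$$\limsup_{k\to\infty}\ L\sum_{i\ge1}|G_i(u_k)-G_i(u)|\le\sum_{i\ge1}2^{-i}\kappa=\kappa\,.$$
Together with \eqref{Defect}, this gives $\lim_kF(u_k)\ge F(u)$. Thus $u$ minimizes $F$ in $X$, and
$$E(u)\le F(u)+\varepsilon\le e+\varepsilon\le e+1\,.$$
By Proposition \ref{PropGamma}(a), the inequality $F(\Pi(u+\psi))\ge F(u)$ reduces to \eqref{OuterMin}.

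\smallskip
\noindent\textbullet~(3) \emph{We have $\Gamma_i(u)>0$ for all $i$.} Suppose that $\Gamma_i(u)=0$. Averaging over $x_0\in\frac14B^i$ and using \eqref{ChoiceDelta}, we find such a point with
$$E(u;B_{6\rho_i}(x_0))\le\left(\frac{24\rho_i}{R_i}\right)^nE(u)\le\tau_i\,.$$
Note that $B_{6\rho_i}(x_0)\subset B^i$. Let $v$ and $y$ be given by Proposition \ref{PropTest}(a), with $\rho=\rho_i$ and $\delta=\delta_i$. Then
$$E(v)\le E(u)+2C_0\tau_i\,.$$
We have $B_{\rho_i}(y)\subset\frac12B^i$. For $x\in B_{\rho_i}(y)$ and $1\le j\le J_i$, the cube $Q(x,2^j\delta_i)$ lies in $B_{2\rho_i}(y)$. The Hopf invariant is unchanged by translations and dilations, so Proposition \ref{PropTest}(b) gives $|H_v(x,2^j\delta_i)|=2^{jm}$ for a.e. such $x$. Hence $\Gamma_i(v)\ge\tau_i$, and
$$G_i(v)-G_i(u)=\tau_i\,.$$
Proposition \ref{PropGamma}(c) with \eqref{ChoiceJ}, and \eqref{Tail}, respectively give
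$$L\sum_{l<i}|G_l(v)-G_l(u)|\le\tau_i\,,\qquad L\sum_{l>i}|G_l(v)-G_l(u)|\le\tau_i\,.$$
Therefore $F(v)-F(u)\le(2C_0-L+2)\tau_i=-\tau_i<0$, which contradicts the minimality of $u$.

The assertion on essential ranges now follows from Proposition \ref{PropGamma}(b). Since small geodesic balls of $N$ are contractible, $u$ is continuous at no point. Finally $E(u)>e$, because minimizers of $E$ are continuous on a nonempty open set \cite{HL,Lu}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainThm}, Part (2): non-integer exponents]
Let $l=\lfloor p\rfloor$, so that $l<p<l+1\le n$. Let $\omega$ be the volume form of $\Sp^l$, and let $\Jac u$ be the distribution $d(u^*\omega)$. By \eqref{Pull2}, $\Jac$ is sequentially weakly continuous on $X$.

If the essential range of $u$ on a ball lies in a contractible open set, then $\omega$ agrees near this range with an exact form. By \eqref{Pull1}, $\Jac u=0$ in this ball. Next, for $\psi$ as in \eqref{OuterMin}, the maps $(x,w)\mapsto\Pi(w+\psi(x))$ and $(x,w)\mapsto w$ from $\R^n\times N$ to $N$ are homotopic. The two pull-backs of $\omega$ thus differ by an exact form, and \eqref{Pull1} gives
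\begin{equation}\label{JacInv}
\Jac\Pi(u+\psi)=\Jac u\,.
\end{equation}

With the balls $B^i$ as above, let $O_i$ be the set of those $u\in X$ for which $\Jac u$ does not vanish identically in $B^i$. It is open in the complete metric space $X$. To see that it is dense, let
$$W=S/|S|\,,\qquad S(x)=(\sin2\pi x_1,\dots,\sin2\pi x_{l+1})\,.$$
Near a zero of $S$, the map $W$ is, in suitable coordinates, the radial projection of $\R^{l+1}\setminus\{0\}$ onto $\Sp^l$. Hence $W\in W^{1,p}_{loc}$, and $\Jac W\ne0$ in every open cube of side $2$. Given $u\in X$, apply Proposition \ref{PropTest}(a) at the center of $B^i$, with $\delta=\rho/\sqrt n$ and $\rho\to0$. The resulting maps belong to $O_i$, and they converge to $u$ in $W^{1,p}$ by \eqref{TestEnergy}.

By Baire's theorem, there is $v\in\bigcap_iO_i$ with $E(v)<e+\varepsilon$. The set $\{u\in X:\Jac u=\Jac v\}$ is sequentially weakly closed, so $E$ has a minimizer $u$ in it. This map satisfies \eqref{OuterMin} by \eqref{JacInv}. It lies in every $O_i$, which gives the assertion on essential ranges. As in Part (1), $E(u)>e$.
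\end{proof}

\section{Hopf invariants along weakly converging sequences}\label{SectFlux}

Here we prove Proposition \ref{PropGamma}. We fix $B,J,\delta$ as in \eqref{DefRho}. Constants $C$ may depend on $n,p,N,\alpha,\beta$ and $B$, but not on $J$ or $\delta$. Further dependence is shown by subscripts. Since $2\le a,b\le p-1$ and $a+b=p+1$, the exponents
$$q=\frac pa\,,\qquad q^*=\frac p{a-1}\,,\qquad s=\frac pb\,,\qquad\theta=\frac pm$$
satisfy $1<q,s<p$ and $0<\theta<1$, as well as
\begin{equation}\label{Exponents}
\frac1{q^*}=\frac1q-\frac1p\,,\qquad\frac1{q^*}+\frac1s=1\,,\qquad\frac\theta q+\frac\theta s=1\,.
\end{equation}

We use the homotopy operator of Iwaniec--Lutoborski \cite[Section 4]{IL}. It is a linear operator $P$ from $j$-forms to $(j-1)$-forms on $B$, bounded from $L^r(B)$ to $W^{1,r}(B)$ for every $1<r<\infty$, such that $dP\gamma=\gamma$ for all closed $\gamma\in L^r(B)$. By \eqref{Pull1}, the forms $u^*\alpha\in L^q$ and $u^*\beta\in L^s$ are closed.

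For $1\le i\le m$ and $x\in\frac34B$, consider the $p$-dimensional face
$$f_i(x)=\{y\in Q(x,\delta):y_i=x_i\}\subset B\,,$$
with an orientation independent of $x$. We define the flux of $u$ through it by
$$\Phi_i^u(x)=\int_{f_i(x)}P(u^*\alpha)\wedge u^*\beta\,.$$
For a.e. $x$, the first factor belongs to $W^{1,q}(f_i(x))\subset L^{q^*}(f_i(x))$ and the second one to $L^s(f_i(x))$. So $\Phi_i^u$ is a.e. defined, and it is measurable by Fubini's theorem.

The following estimate, in the spirit of Lions' concentration-compactness lemma \cite{Li}, says that only concentration can change the fluxes in a weak limit.

\begin{lem}\label{LemFlux}
Let $u_k\rightharpoonup u$ in $W^{1,p}(\Omega,N)$ and let $\kappa$ be as in \eqref{DefKappa}. Then, for $1\le i\le m$,
$$\limsup_{k\to\infty}\ \delta^{-p}\int_{\frac34B}|\Phi_i^{u_k}-\Phi_i^u|^\theta\,dx\le C\kappa\,.$$
\end{lem}

\begin{proof}
We write $\|\cdot\|_r$ for the norm of $L^r(B)$ and $\|\cdot\|_{r,x}$ for that of $L^r(f_i(x))$. By Fubini's theorem,
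\begin{equation}\label{Fubini}
\delta^{-p}\int_{\frac34B}\|h\|_{r,x}^r\,dx\le\|h\|_r^r\,.
\end{equation}
For an $(a-1)$-form $\zeta\in W^{1,q}(B)$ and a $b$-form $\sigma\in L^s(B)$, set
$$D(\zeta,\sigma)=\delta^{-p}\int_{\frac34B}\bigg|\int_{f_i(x)}\zeta\wedge\sigma\bigg|^\theta dx\,.$$
Since $\theta<1$, $D$ is subadditive in each argument. The Sobolev inequality on a $p$-dimensional cube of side $\delta$ gives
$$\|\zeta\|_{q^*,x}\le C\left(\|\nabla\zeta\|_{q,x}+\delta^{-1}\|\zeta\|_{q,x}\right)$$
for a.e. $x$. We apply H\"older's inequality on the face, and then in $x$ with exponents $q/\theta$ and $s/\theta$. By \eqref{Exponents} and \eqref{Fubini}, we obtain
\begin{equation}\label{D1}
D(\zeta,\sigma)\le C\left(\|\nabla\zeta\|_q+\delta^{-1}\|\zeta\|_q\right)^\theta\|\sigma\|_s^\theta\,.
\end{equation}
Jensen's inequality and \eqref{Fubini} also give
\begin{equation}\label{D2}
D(\zeta,\sigma)\le C_\delta\left(\int_B|\zeta||\sigma|\,dx\right)^\theta.
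\end{equation}

Let $\eta_k=P(u_k^*\alpha)$, $\eta=P(u^*\alpha)$, $\sigma_k=u_k^*\beta$ and $\sigma=u^*\beta$. By \eqref{Pull2}, $\eta_k\rightharpoonup\eta$ in $W^{1,q}(B)$ and $\sigma_k\rightharpoonup\sigma$ in $L^s(B)$. The quantity to be estimated is at most
$$D(\eta_k-\eta,\sigma_k)+D(\eta,\sigma_k-\sigma)\,.$$
We treat these terms in two steps.

\begin{Step}\label{Step1}
For all $M>0$, we have $\limsup_kD(\eta_k-\eta,\sigma_k)\le C\kappa_M$.
\end{Step}

\begin{proof}[Proof of Step \ref{Step1}]
We pass to a subsequence along which the upper limit is a limit. Let $Z_k=\{|du_k|>M\}$ and $\xi_k=P(\mathbf 1_{Z_k}u_k^*\alpha)$. Since $|u_k^*\alpha|^q+|\sigma_k|^s\le C|du_k|^p$, we have
\begin{equation}\label{Tails}
\limsup_{k\to\infty}\|\xi_k\|_{W^{1,q}}\le C\kappa_M^{1/q}\,,\qquad\limsup_{k\to\infty}\|\mathbf 1_{Z_k}\sigma_k\|_s\le C\kappa_M^{1/s}\,.
\end{equation}
The forms $\eta_k-\xi_k$ are the images under $P$ of uniformly bounded forms. They are therefore bounded in $W^{1,2n}(B)$. After a further extraction, $\xi_k\rightharpoonup\xi$ in $W^{1,q}(B)$, and $\eta_k-\xi_k$ converges uniformly, necessarily to $\eta-\xi$. Setting $\zeta_k=\xi_k-\xi$, we get $\eta_k-\eta=\zeta_k+\zeta_k'$, where
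$$\|\zeta_k'\|_\infty\to0\,,\qquad\|\zeta_k\|_q\to0\,,\qquad\limsup_{k\to\infty}\|\nabla\zeta_k\|_q\le C\kappa_M^{1/q}\,.$$
Now
$$D(\eta_k-\eta,\sigma_k)\le D(\zeta_k,\mathbf 1_{Z_k}\sigma_k)+D(\zeta_k,\mathbf 1_{B\setminus Z_k}\sigma_k)+D(\zeta_k',\sigma_k)\,.$$
The last two terms tend to zero by \eqref{D2}, because $|\sigma_k|\le CM^b$ outside $Z_k$ and $(\sigma_k)$ is bounded in $L^1$. By \eqref{D1} and \eqref{Tails}, the upper limit of the first term is at most $C\kappa_M^{\theta/q+\theta/s}=C\kappa_M$.
\end{proof}

\begin{Step}\label{Step2}
We have $D(\eta,\sigma_k-\sigma)\to0$.
\end{Step}

\begin{proof}[Proof of Step \ref{Step2}]
By \eqref{D1} and density, it suffices to prove this when $\eta$ is replaced by a form $\tilde\eta$ which is smooth on $\overline B$. Let $\vartheta_k=P(\sigma_k-\sigma)$. Then $d\vartheta_k=\sigma_k-\sigma$. Moreover $\vartheta_k\rightharpoonup0$ in $W^{1,s}(B)$, so that $\|\vartheta_k\|_s\to0$.

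Let $\chi$ be smooth and compactly supported in the relative interior of the face $f_i(x)-x$, which does not depend on $x$. For a.e. $x$, the restriction of $\vartheta_k$ to $f_i(x)$ is in $W^{1,s}$. We split $\tilde\eta$ by means of $\chi(\cdot-x)$ and integrate the compactly supported part by parts. This gives
$$\bigg|\int_{f_i(x)}\tilde\eta\wedge d\vartheta_k\bigg|\le C_{\tilde\eta,\chi,\delta}\|\vartheta_k\|_{s,x}+C_{\tilde\eta}\|1-\chi\|_{L^{q^*}}\|\sigma_k-\sigma\|_{s,x}\,.$$
By \eqref{Fubini} and H\"older's inequality,
$$\limsup_{k\to\infty}D(\tilde\eta,\sigma_k-\sigma)\le C_{\tilde\eta,\delta}\,\|1-\chi\|_{L^{q^*}}^\theta\,\sup_k\|\sigma_k-\sigma\|_s^\theta\,.$$
Since $q^*<\infty$, the right-hand side can be made arbitrarily small by the choice of $\chi$.
\end{proof}

\noindent Lemma \ref{LemFlux} follows from these two steps by letting $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropGamma}]
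Let $x\in\frac12B$ and $1\le j\le J$. By \eqref{DefRho}, $Q(x,2^j\delta)\subset\frac34B$. The boundary of this cube is tiled by faces $f_i(x+\delta z)$ with $z\in\Z^m\times\{0\}$, and there are $2\cdot2^{jp}$ of them for each $i$. By Lemma \ref{LemSlice}, for a.e. $x$,
\begin{equation}\label{SumFlux}
H_u(x,2^j\delta)=\sum_{(i,z)}\pm\,\Phi_i^u(x+\delta z)\,,
\end{equation}
where the pairs $(i,z)$ and the signs depend only on $j$. In particular, the integrand in \eqref{DefGamma} is measurable.

Properties (a) and (b) follow from Lemma \ref{LemHopf}. If $u=v$ outside $B_r(x_0)$, then $H_u(x,2^j\delta)=H_v(x,2^j\delta)$ for a.e. $x$ outside the $r$-neighborhood of $x_0-\partial Q(0,2^j\delta)$. For $r\le1$, this neighborhood has measure at most $C_{J,\delta}\,r^{n-p}$. This proves (c).

We turn to (d). For every $t\ge0$, splitting the sum according to whether or not $2^j\le t^{1/m}$, we find
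\begin{equation}\label{Dyadic}
\sum_{j\ge1}2^{jp}\min(2^{-jm}t,1)=\sum_{j\ge1}\min(2^{-j}t,2^{jp})\le4\,t^{\theta}\,.
\end{equation}
Let $t_i=|\Phi_i^{u_k}-\Phi_i^u|$. The function $t\mapsto\min(|t|,1)$ is subadditive. Hence \eqref{SumFlux} and \eqref{Dyadic} give
\begin{align*}
|\Gamma(u_k)-\Gamma(u)|&\le\frac{2}{J\delta^p}\sum_{i=1}^m\int_{\frac34B}\sum_{j=1}^J2^{jp}\min(2^{-jm}t_i,1)\,dx\\
&\le\frac8J\sum_{i=1}^m\delta^{-p}\int_{\frac34B}t_i^\theta\,dx\,.
\end{align*}
Lemma \ref{LemFlux} now yields \eqref{KeyEst}.
\end{proof}

\section{Proof of Proposition \ref{PropTest}}\label{SectTest}

\begin{proof}[Proof of Proposition \ref{PropTest}, Part (a)]
We use the opening technique of Brezis--Li \cite{BL}. Fix Borel representatives of $u$ and $W$ with values in $N$. Balls without a specified center are centered at $0$.

Let $\Theta:\R^n\to\R^n$ be a radial $5$-Lipschitz map which vanishes in $B_{4\rho}$, is the identity outside $B_{5\rho}$, and maps $B_{5\rho}$ into itself. For $y\in B_\rho(x_0)$, set
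$$u_y(x)=u(y+\Theta(x-y))\,.$$
This map is constant in $B_{4\rho}(y)$ and equals $u$ outside $B_{5\rho}(y)$. For a smooth $\R^\nu$-valued map $u$, the chain rule and Fubini's theorem give
\begin{align*}
\int_{B_\rho(x_0)}E(u_y;B_{5\rho}(y))\,dy&\le C\int_{B_{5\rho}}\int_{B_\rho(x_0)}|du|^p(y+\Theta(\xi))\,dy\,d\xi\\
&\le C\rho^nE(u;B_{6\rho}(x_0))\,,
\end{align*}
with $C=C(n,p)$. The same estimate holds for the $L^p$ norms of the maps. We apply both estimates to the differences of a rapidly converging smooth approximation of $u$. This shows that, for our map $u\in X$, we have $u_y\in X$ for a.e. $y$, and that the estimate persists. We may thus fix $y$ with $u_y\in X$ and
$$E(u_y;B_{6\rho}(x_0))\le CE(u;B_{6\rho}(x_0))\,.$$

Next, let $\Psi:\R^n\to\R^n$ be a radial $2$-Lipschitz map which is the identity in $B_{2\rho}$ and vanishes outside $B_{3\rho}$. Set $w_z(\xi)=W(\Psi(\xi)/\delta+z)$. By the same argument and by periodicity, $w_z\in W^{1,p}_{loc}$ for a.e. $z$, and
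$$\int_{[0,1]^n}E(w_z;B_{3\rho})\,dz\le C\delta^{-p}\rho^nE(W;[0,1]^n)\,.$$
We fix $z$ for which $E(w_z;B_{3\rho})$ is at most the right-hand side. Outside $B_{3\rho}$, the map $w_z$ is equal to the constant $W(z)$.

Let $v=w_z(\cdot-y)$ in $B_{3\rho}(y)$ and $v=u_y$ outside $B_{4\rho}(y)$. In the remaining annulus, let $v$ depend only on $|x-y|$ and follow, at constant speed, a shortest geodesic of $N$ from $W(z)$ to $u(y)$. Then $v\in X$. The energy in the annulus is at most $C_N\rho^{n-p}\le C_N\delta^{-p}\rho^n$, so \eqref{TestEnergy} holds. Renaming $z-y/\delta$ as $z$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropTest}, Part (b)]
After a homotopy, the map $\varphi$ in $(H_p)$ is smooth, and homogeneous of degree zero in a small punctured ball around $0$. There $|d\varphi(x)|\le C/|x|$. Since $p<m$, we get $\varphi\in W^{1,p}(\T^m,N)$. We set
$$W(x)=\varphi\left((x_1,\dots,x_m)\bmod\Z^m\right).$$

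Let $r\ge1$ be an integer and assume that none of $x_1,\dots,x_m$ is an integer. We view $Q=Q(x,r)$ as a cube of $\R^m$. Its boundary misses $\Z^m$, so we can choose a small closed ball $\mathcal B\subset\T^m$ around $0$ which misses the image of $\partial Q$.

Since $2\le a,b\le m-2$, the forms $\varphi^*\alpha$ and $\varphi^*\beta$ are exact in $\mathcal B\setminus\{0\}$. Cutting off their primitives near $0$, we obtain smooth closed forms $\tilde\alpha,\tilde\beta$ on $\T^m$ which agree with them outside $\mathcal B$. These forms represent the two classes in $(H_p)$. By our normalization, $\int_{\T^m}\tilde\alpha\wedge\tilde\beta=1$. We lift them to $\R^m$ and write $\tilde\alpha=d\eta$ there. Stokes' theorem and periodicity give
$$H_W(x,r)=\int_{\partial Q}\eta\wedge\tilde\beta=\int_Q\tilde\alpha\wedge\tilde\beta=r^m\,,$$
as required.
\end{proof}

\appendix
\section{The Hopf invariant of a Sobolev map}\label{App}

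The integral formula \eqref{DefH} goes back to Whitehead \cite{Wh}; see \cite{Ri98,HR} for its use with Sobolev maps. We prove here the properties needed above. We are in the setting of Part (1) of Theorem \ref{MainThm}, with $q,q^*,s$ as in \eqref{Exponents}.

Let $\Sigma$ be the oriented boundary of an $m$-dimensional cube. We identify it with $\Sp^p$ by the radial projection, which is bi-Lipschitz. Sobolev maps, forms and the distributional exterior derivative on $\Sigma$ are defined through this identification. As the exponent equals the dimension, $C^\infty(\Sp^p,N)$ is dense in $W^{1,p}(\Sp^p,N)$ (Schoen--Uhlenbeck \cite{SU}).

A \emph{potential} of $v\in W^{1,p}(\Sigma,N)$ is an $(a-1)$-form $\eta\in L^{q^*}(\Sigma)$ such that $d\eta=v^*\alpha$ in the sense of distributions.

\begin{lem}\label{LemHopf}
Every $v\in W^{1,p}(\Sigma,N)$ has a potential $\eta$. The number $H(v)=\int_\Sigma\eta\wedge v^*\beta$ does not depend on $\eta$, and it is continuous with respect to $v\in W^{1,p}$. Moreover:
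\begin{enumerate}
\item $H(\Pi(v+\psi))=H(v)$ for all Lipschitz $\psi:\Sigma\to\R^\nu$ with $\|\psi\|_\infty<r_0$;
\item $H(v)=0$ if $v$ takes its values in a compact subset of a contractible open set $U\subset N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v_k$ be smooth maps into $N$ converging to $v$ in $W^{1,p}$. For every smooth $j$-form $\gamma$ with $1\le j\le p$, the map $v\mapsto v^*\gamma$ is continuous from $W^{1,p}$ to $L^{p/j}$. In particular, $v^*\alpha$ is closed.

The sphere $\Sp^p$ has no cohomology in degrees $a$ and $b$. By Hodge theory, $\eta=d^*\Delta^{-1}(v^*\alpha)\in W^{1,q}\subset L^{q^*}$ is a potential, and it depends continuously on $v$. The difference $\zeta$ of two potentials is closed, and the forms $v_k^*\beta$ are smooth and exact. Hence
$$\int_\Sigma\zeta\wedge v^*\beta=\lim_{k\to\infty}\int_\Sigma\zeta\wedge v_k^*\beta=0\,.$$
So $H$ is well defined and continuous.

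Let $V:\Sp^p\times[0,1]\to N$ be smooth. We can write $V^*\alpha=d\eta$, and then $d(\eta\wedge V^*\beta)=V^*(\alpha\wedge\beta)=0$. By Stokes' theorem, $H$ is a homotopy invariant of smooth maps. The same holds for Lipschitz maps, since they are limits of smooth maps both uniformly and in $W^{1,p}$. Thus $H(\Pi(v_k+\psi))=H(v_k)$, and (1) follows by letting $k\to\infty$.

For (2), write $\alpha=d\gamma$ in $U$. The form $\gamma\wedge\beta$ is closed, so $\gamma\wedge\beta=d\gamma'$ in $U$. We multiply $\gamma$ and $\gamma'$ by a cut-off function equal to $1$ near the given compact set, so that they become forms on $N$. By approximation, $v^*\gamma$ is a potential of $v$, and
$$H(v)=\int_\Sigma v^*(d\gamma')=\lim_{k\to\infty}\int_\Sigma v_k^*(d\gamma')=0\,.$$
This concludes the proof.
\end{proof}

\begin{lem}\label{LemSlice}
Let $u\in W^{1,p}(\Omega,N)$ and $r>0$. For a.e. $x$ with $Q(x,r)\subset\Omega$, the restriction of $u$ to $\Sigma=\partial Q(x,r)$ belongs to $W^{1,p}(\Sigma,N)$, so that $H_u(x,r):=H(u|_\Sigma)$ is defined. If $B\Subset\Omega$ is a ball and $\eta\in W^{1,q}(B)$ satisfies $d\eta=u^*\alpha$, then
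$$H_u(x,r)=\int_{\partial Q(x,r)}\eta\wedge u^*\beta$$
for a.e. $x$ with $Q(x,r)\subset B$.
\end{lem}

\begin{proof}
Let $u_k$ and $\eta_k$ be mollifications of $u$ and $\eta$. By Fubini's theorem, along a subsequence and for a.e. $x$, they converge on each face of $\Sigma$, in $W^{1,p}$ and in $W^{1,q}$ respectively. The maps $u_k|_\Sigma$ are Lipschitz and form a Cauchy sequence in $W^{1,p}(\Sigma)$. Thus $u|_\Sigma\in W^{1,p}(\Sigma,N)$, and its differential is the tangential part of $du$.

By the Sobolev inequality on each face, $\eta_k\to\eta$ in $L^{q^*}(\Sigma)$, while $d\eta_k\to u^*\alpha$ in $L^q(\Sigma)$. The pull-back of smooth forms by a Lipschitz map commutes with $d$ in the sense of distributions. Passing to the limit, the pull-back of $\eta$ to $\Sigma$ is a potential of $u|_\Sigma$, which gives the formula.
\end{proof}

\end{document}
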